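\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prelim}[theorem]{}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hC}{hC_2}
\newcommand{\tC}{tC_2}
\newcommand{\et}{\text{\'et}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
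\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Hermitian $K$-theory without inverting $2$]{The homotopy fixed point theorem in Hermitian $K$-theory without inverting $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Hermitian $K$-theory agrees $2$-adically with the homotopy fixed points of $K$-theory for quasi-compact quasi-separated schemes of finite dimension and bounded virtual cohomological dimension that are regular at their points of characteristic $2$. Regularity cannot be omitted: the statement is false for $\Z/4$, and it holds locally on a local complete intersection of finite type over $\FF_2$ if and only if that scheme is regular. We also replace the bound on cohomological dimension by a completion theorem. In particular, for every field the Tate spectrum of $K$-theory is computed by the $I$-adic completion of the Witt ring, and this tells exactly which fields satisfy the homotopy fixed point theorem. Applications concern classical Grothendieck-Witt groups and the effect of inverting $2$.
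\end{abstract}
\maketitle

\section{Introduction}

A real vector bundle is a complex one with a conjugation. The stable form of this remark is the equivalence $KO\simeq KU^{\hC}$, which reduces calculations in real $K$-theory to complex $K$-theory and the cohomology of the group $C_2$ of order $2$. For a scheme $X$, the part of conjugation is played by duality of vector bundles, and that of $KO$ by Hermitian $K$-theory, or Grothendieck-Witt theory. Thomason's homotopy limit problem \cite{Tho} asks whether
\begin{equation}\label{eq:intro}
GW(X)\longrightarrow K(X)^{\hC}
\end{equation}
is a $2$-adic equivalence. Williams conjectured a positive answer for rings \cite{Wil}.

Hu, Kriz and Ormsby \cite{HKO} proved this for fields of characteristic $0$ and finite virtual cohomological dimension. Berrick, Karoubi, Schlichting and {\O}stv{\ae}r \cite{BKSO} extended it to noetherian schemes of finite dimension with an ample family of line bundles, under two main hypotheses: $2$ is invertible, and the virtual mod-$2$ cohomological dimensions of the residue fields are bounded. Other proofs and motivic versions, all with $2$ invertible, are in \cite{RSO,Hea,BH}. Calm\`es, Dotto, Harpaz, Hebestreit, Land, Moi, Nardin, Nikolaus and Steimle \cite[\S3.1]{CDH3} then treated perfect fields of characteristic $2$ and Dedekind rings whose fraction field is a number field. In the negative direction, there are counterexamples among fields of infinite cohomological dimension \cite{HKO} and among noncommutative rings \cite{BKO}. For the classical variant of the problem, the failure of periodicity in symmetric $L$-theory is an obstruction \cite[\S3.1]{CDH3}.

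This paper examines both main hypotheses of \cite{BKSO}. We show first that invertibility of $2$ can be weakened to regularity at the points of characteristic $2$ (Theorem \ref{thm:main}). This covers all regular schemes of finite type over $\Z$, in any dimension and with any ramification. The noetherian and ampleness assumptions disappear as well.

One would like to have no condition at $2$ at all. That statement is false, even for the periodic form of the problem, in which the obstruction just mentioned is absent. It fails for $\Z/4$, for $\FF_2[x]/x^2$ and for $\Z[C_2]$. More generally, it fails near every singular point of a local complete intersection of finite type over $\FF_2$ (Theorem \ref{thm:singular}).

As for the second hypothesis, we calculate the fiber of \eqref{eq:intro} for every field (Theorem \ref{thm:fields}). Its only homotopy groups are copies of $\widehat W/W$, where $\widehat W$ is the completion of the Witt ring at the fundamental ideal. A corresponding result holds for $\Z[\frac12]$-schemes of finite dimension (Theorem \ref{thm:completion}).

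The positive results come from the motivic filtration of the Tate spectrum $K(k)^{\tC}$. The resulting spectral sequence has the same form as the one computed by R\"ondigs and {\O}stv{\ae}r for Witt theory \cite{RO}, which was compared with homotopy fixed points in \cite{RSO}. What we exploit is that it converges at a rate independent of the field. This uniformity lets us pass through filtered colimits, which the Tate construction does not preserve, and so apply the descent and d\'evissage theorems of Calm\`es, Harpaz and Nardin \cite{CHN}.

For the negative result we produce infinitely many classes in $L$-theory from products of real projective spaces, and show by compactness that the Tate spectrum cannot accommodate them while remaining countable. The classes are detected by Wu classes in the sense of Weiss \cite{Wei}. The target of this invariant is familiar from real topological Hochschild homology \cite{DMPR}, and our nonvanishing argument is in the spirit of Avramov's support varieties \cite{Avr}.

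\section{Statement of results}

For a field $k$ of characteristic $\ne2$, let $d(k)$ be the mod-$2$ cohomological dimension of $k(\sqrt{-1})$. In characteristic $2$, let $d(k)=\log_2[k:k^2]$. For a scheme $X$, let $d(X)$ be the supremum of $d(k(x))$ over $x\in X$.

\begin{definition}
A scheme $X$ is \emph{admissible} if it is quasi-compact and quasi-separated (qcqs) of finite Krull dimension, $d(X)<\infty$, and $\cO_{X,x}$ is a regular noetherian ring whenever $k(x)$ has characteristic $2$.
\end{definition}

The schemes considered in \cite{BKSO} are admissible. So is every scheme of finite type over $\Z$ that is regular at its points of characteristic $2$, and every smooth variety over a field of characteristic $2$ with $[k:k^2]<\infty$.

Let $\cL$ be a line bundle on $X$. We write $GW^{[n]}(X,\cL)$ for the Grothendieck-Witt spectrum of perfect complexes with homotopy symmetric forms valued in $\cL[n]$, as in \cite{CDH2,CHN}. It agrees with the spectrum used in \cite{BKSO} for the schemes considered there. Classical forms are discussed in Section \ref{sec:appl}. Let $K^{[n]}(X,\cL)$ be connective $K$-theory with the corresponding $C_2$-action. We study the map
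\begin{equation}\label{eq:map}
GW^{[n]}(X,\cL)\longrightarrow K^{[n]}(X,\cL)^{\hC}
\end{equation}
and its fiber $\cF^{[n]}(X,\cL)$. The fiber is unchanged on passing to the non-connective theories $\mathbb GW$ and $\KK$. A $2$-adic equivalence is a map that is an equivalence mod $2$, and hence mod $2^\nu$ for all $\nu$.

\begin{theorem}[Homotopy Fixed Point Theorem]\label{thm:main}
If $X$ is admissible, then \eqref{eq:map} is a $2$-adic equivalence for all $n$ and $\cL$. If in addition no residue field of $X$ is formally real, then \eqref{eq:map} is an equivalence.
\end{theorem}

\begin{theorem}[Failure at singular points]\label{thm:singular}
Let $X$ be of finite type over $\Z$, and let $x$ be a closed point of characteristic $2$ such that $\cO_{X,x}$ is a complete intersection but is not regular. Assume that $2=0$ in $\cO_{X,x}$ or that $2\notin\fm_x^2$. Then $x$ has arbitrarily small affine open neighborhoods $U$ such that, for every $n$, the map
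\[
GW^{[n]}(U)\longrightarrow K^{[n]}(U)^{\hC}
\]
is not a $2$-adic equivalence.
\end{theorem}

\begin{corollary}\label{cor:iff}
Let $X$ be a local complete intersection of finite type over $\Z$. Assume that $X$ is an $\FF_2$-scheme, or that $2\notin\fm_x^2$ for all closed points $x$ of characteristic $2$. Then \eqref{eq:map} is a $2$-adic equivalence for all open subschemes of $X$ if and only if $X$ is regular at its points of characteristic $2$.
\end{corollary}

\begin{remark}
We do not know whether Corollary \ref{cor:iff} holds for all schemes of finite type over $\Z$. Our proof does not cover singularities that are not complete intersections, nor those with $0\neq2\in\fm_x^2$.
\end{remark}

Next we drop the bound on $d(X)$. Let $W(k)$ be the Witt ring of symmetric bilinear forms over a field $k$, let $I(k)$ be its fundamental ideal, and put $\widehat W(k)=\lim_r W(k)/I^r(k)$. Set $\varpi=2$ in characteristic $2$ and $\varpi=4$ otherwise.

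\begin{theorem}[Completion Theorem for fields]\label{thm:fields}
Let $k$ be any field.
\begin{enumerate}
\item The group $\pi_iK(k)^{\tC}$ is $\widehat W(k)$ if $\varpi$ divides $i$, and is zero otherwise. The map from symmetric $L$-theory induces $W(k)\to\widehat W(k)$.
\item The map $GW_i^{[n]}(k)\to\pi_iK^{[n]}(k)^{\hC}$ is bijective for $i\not\equiv n\bmod\varpi$. For $i\equiv n\bmod\varpi$ it is injective with cokernel $\widehat W(k)/W(k)$.
\item The map \eqref{eq:map} for $k$ is a $2$-adic equivalence if and only if $I^r(k(\sqrt{-1}))=0$ for some $r$. It is an equivalence if and only if $I^r(k)=0$ for some $r$.
\end{enumerate}
\end{theorem}

Let $\mathbf I^r(\cL)$ be the $r$th power of the fundamental ideal in the Nisnevich sheaf of Witt groups with values in $\cL$.

\begin{theorem}[Completion Theorem for schemes]\label{thm:completion}
Let $X$ be a qcqs $\Z[\frac12]$-scheme of finite Krull dimension. There is a strongly convergent spectral sequence abutting to $\pi_{q-p}\cF^{[n]}(X,\cL)$ with
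\[
E_2^{p,q}=H^p\Big(R\lim_rR\Gamma_{\mathrm{Nis}}\big(X,\mathbf I^r(\cL)\big)\Big)\quad\text{for }q\equiv n\bmod4,
\]
and $E_2^{p,q}=0$ for other $q$.
\end{theorem}

The Hermitian Quillen-Lichtenbaum theorem of \cite{BKSO} also extends. A superscript $\et$ denotes \'etale hypersheafification. A map is \emph{$m$-coconnected} if its fiber has $\pi_i=0$ for $i\ge m$.

\begin{theorem}[Hermitian Quillen-Lichtenbaum]\label{thm:QL}
Let $X$ be admissible and $\nu\geq1$. Suppose that $\KK/2^\nu\to(\KK/2^\nu)^{\et}$ is $m$-coconnected on all qcqs \'etale $X$-schemes. Then so is
\[
\mathbb GW^{[n]}(-,\cL)/2^\nu\longrightarrow\big(\mathbb GW^{[n]}(-,\cL)/2^\nu\big)^{\et}.
\]
\end{theorem}

Such an $m$, depending only on $d(X)$, is provided by Clausen and Mathew \cite[Theorems 1.1--1.3]{CM}.

\section{Preliminaries}

This section recalls the results that we use and fixes some language for towers. We often omit $n$ and $\cL$. Tensor products are derived, and $\sigma$ is the sign representation of $C_2$.

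\begin{prelim}\label{pre:KR}\textbf{Real $K$-theory.}
\begin{enumerate}
\item There is a genuine $C_2$-spectrum $KR(X)$ with underlying spectrum $K(X)$, fixed points $GW(X)$, and geometric fixed points the symmetric $L$-theory spectrum $L(X)$. Hence $\cF(X)$ is the fiber of $L(X)\to K(X)^{\tC}$. Shifting the duality by $n$ tensors $KR$ with $S^{n-n\sigma}$, and so shifts $\cF$ by $n$ \cite{CDH2}. For the untwisted duality, $L\to K^{\tC}$ is a ring map. There is a non-connective version $\KK R$, with geometric fixed points $\LL$, and $L\to\LL$ is the pullback of $K^{\tC}\to\KK^{\tC}$ \cite{CDH4}.
\item The presheaf $\KK R$ satisfies Nisnevich descent on qcqs schemes \cite{CHN}. It preserves filtered colimits of rings. Indeed, $\KK$ and $L$ preserve filtered colimits of Poincar\'e categories, and homotopy fixed points preserve filtered colimits of spectra that are uniformly bounded above.
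\item (D\'evissage.) For a regular local ring of dimension $e$ with residue field $k$, the spectrum $KR^{[n]}$ with support in the closed point is equivalent to $KR^{[n-e]}(k)$ \cite{CHN}.
\item (Rigidity.) For a henselian local ring $R$ with $\frac12\in R$ and residue field $k$, the maps $L(R)\to L(k)$ and $K(R)/2\to K(k)/2$ are equivalences. This is due to Knebusch and Gabber; see \cite[\S3]{BKSO}.
\end{enumerate}
\end{prelim}

\begin{prelim}\label{pre:W}\textbf{Witt rings.}
For a field $k$, the ring $L_*(k)$ is a Laurent polynomial ring over $W(k)$ on a generator of degree $\varpi$ \cite{CDH3}. Put $k'=k(\sqrt{-1})$.
\begin{enumerate}
\item Pfister forms give isomorphisms $K^M_q(k)/2\cong I^q(k)/I^{q+1}(k)$ \cite{OVV,Kat}.
\item (Arason-Pfister.) A form of dimension less than $2^r$ whose class lies in $I^r(k)$ is zero in $W(k)$ \cite[Theorem 6.18]{EKM}. In particular, $\bigcap_r I^r(k)=0$.
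\item We have $I^{r+1}(k')=I(k')\cdot I^r(k)$. If $I^r(k')=0$, then $I^r(k)$ is torsion free and $I^{r+1}(k)=2I^r(k)$ \cite[\S\S34, 35]{EKM}.
\end{enumerate}
We have $I^r(k')=0$ for $r>d(k)$, by (1), (2) and the calculation of $K^M_*/2$ in \cite{Voe,Kat}. If $k$ is not formally real, then $W(k)$ is torsion, so $I^r(k)=0$ for $r>d(k)$.
\end{prelim}

\begin{prelim}\label{pre:mot}\textbf{The motivic filtration.}
Over a prime field, duality acts on the motivic spectrum $KGL$ by $E_\infty$-ring maps \cite{CHN}, and it sends the Bott class $\beta$ to $-\beta$. The slice filtration is functorial and multiplicative \cite{GRSO}, with associated graded ring $H\Z[\beta^{\pm1}]$ \cite{Lev}. For every field $k$ we obtain a multiplicative $C_2$-equivariant filtration $\Fil^qK(k)$, $q\ge0$. Here $\Fil^q$ is $q$-connective and $\Fil^1=\tau_{\ge1}K(k)$.

The spaces of maps $H\Z\to H\Z$ and $H\Z\otimes H\Z\to H\Z$ are discrete. Therefore the action on the $q$th slice is the sign action $(-1)^q$, compatibly with products. In other words,
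\begin{equation}\label{eq:gr}
\gr^qK(k)\simeq\Z(q)(k)[q]\otimes S^{q\sigma},
\end{equation}
with trivial action on the first factor.

The mod-$2$ motivic cohomology ring of $k$ is $K^M_*(k)/2\,[\tau]$, with $\tau\in H^0(k,\Z/2(1))$, if $k$ has characteristic $\neq2$ \cite{Voe}. It is $K^M_*(k)/2$ in characteristic $2$ \cite{GL}. So $(\gr^qK(k))/2$ has homotopy only in degrees from $q$ to $2q$.
\end{prelim}

\begin{prelim}\label{pre:tower}\textbf{Towers.}
A family of towers of spectra is \emph{uniformly null} if for each $r$ there is an $r'\geq r$ such that, in every member of the family, the map from stage $r'$ to stage $r$ is zero on homotopy groups. We use the same term for towers of abelian groups. This property is closed under extensions.

Let $E$ be a genuine $C_2$-spectrum with underlying spectrum $E^e$ and geometric fixed points $E^\varphi$. For $r\ge0$ put
\[
\cF_r(E)=\fib\big(E^\varphi\longrightarrow(\tau_{\le r}E^e)^{\tC}\big).
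\]
By \ref{pre:KR}(1), $KR(X)$ and $\KK R(X)$ give the same tower, which we denote by $\cF_r(X)$. Its limit is $\cF(X)$, since the Tate construction preserves limits of Postnikov towers \cite[Lemma I.2.6]{NS}.
\end{prelim}

\begin{lemma}\label{lem:tower}
Each $\cF_r$ preserves filtered colimits and direct sums. For a cofiber sequence $E'\to E\to E''$, the fibers of
\[
\cF_r(E')\longrightarrow\fib\big(\cF_r(E)\to\cF_r(E'')\big)
\]
form a tower with null transition maps.
\end{lemma}

\begin{proof}
The Tate construction preserves filtered colimits of $r$-truncated spectra, which proves the first claim. On underlying spectra, the fiber of $\tau_{\le r}E'\to\fib(\tau_{\le r}E\to\tau_{\le r}E'')$ is concentrated in degree $r$. An equivariant map from a spectrum concentrated in degree $r+1$ to one concentrated in degree $r$ is null. Now apply the Tate construction.
\end{proof}

\begin{prelim}\label{pre:Wu}\textbf{Wu classes.}
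Let $R$ be a commutative ring and $\delta\in\Z$. Give $R[\delta]$ the trivial action, and regard $B=(R[\delta])^{\tC}$ as an $R$-module through the Tate-valued Frobenius $R\to R^{\tC}$. For a perfect complex $Y$ there is a natural equivalence
\[
\hom_R(Y\otimes_RY,R[\delta])^{\tC}\simeq\hom_R(Y,B)
\]
\cite[\S3.2]{CDH1}. So a symmetric form on $Y$ with values in $R[\delta]$ has a \emph{Wu class} $w_Y\colon Y\to B$; compare \cite{Wei}.

A nondegenerate form also has an inverse $c_Y\in\pi_\delta(Y\otimes_RY)$. The element $(w_Y\otimes w_Y)(c_Y)$ is additive in $Y$. It vanishes if $Y$ has a Lagrangian $Y_0$, because $w_Y$ then factors through $Y/Y_0$ and $c_Y$ maps to zero in $(Y/Y_0)^{\otimes2}$. We obtain a homomorphism
\begin{equation}\label{eq:iota}
\iota\colon L_0^{[\delta]}(R)\longrightarrow\pi_\delta(B\otimes_RB).
\end{equation}
\end{prelim}

\section{Proofs}

We begin with fields. Put $T_q=(K(k)/\Fil^q)^{\tC}$.

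\begin{proposition}\label{prop:ss}
For every field $k$, the map $L_*(k)\to\pi_*T_q$ has kernel $I^qL_*(k)$. Its image is the image of $\pi_*T_{q+1}\to\pi_*T_q$.
\end{proposition}

\begin{proof}
Consider the multiplicative spectral sequence with $E_1^q=\pi_*(\gr^qK(k))^{\tC}$. We call $q$ the weight. By \eqref{eq:gr}, and because $\Z(q)(k)/2$ is bounded,
\[
(\gr^qK(k))^{\tC}\simeq\Z(q)(k)[q]\otimes_\Z\Z^{\tC}.
\]
We have $\pi_*\Z^{\tC}=\FF_2[b^{\pm1}]$ with $|b|=2$, and $\Z^{\tC}$ splits as a $\Z$-module. Its Postnikov filtration therefore induces a multiplicative filtration on $E_1$, finite in each bidegree, whose associated graded ring is mod-$2$ motivic cohomology with $b^{\pm1}$ adjoined. There is a ring map $K^M_*(k)/2\to E_1$, since $K_q^M(k)=\pi_0\Z(q)(k)[q]$. It follows that
\[
E_1=\begin{cases}K^M_*(k)/2\,[\tau,b^{\pm1}]&\text{in characteristic }\ne2,\\ K^M_*(k)/2\,[b^{\pm1}]&\text{in characteristic }2.\end{cases}
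\]
Here $K^M_q(k)/2$ has weight $q$ and degree $0$. The class $\tau$ has weight $1$ and degree $1$, and is represented by $-1\in K_1(k)$.

For $a\in k^\times$, the class $\langle a\rangle-1$ has rank zero and so lifts to $(\Fil^1)^{\hC}$. It is detected there by its discriminant in $H^1(C_2;K_1(k))=k^\times/2$. By multiplicativity, $I^q(k)$ maps to filtration $q$ and Pfister forms are detected by the corresponding symbols. The periodicity generator of $L_*(k)$ is a unit, so it is detected by $b^{\varpi/2}$. Thus the subring
\begin{equation}\label{eq:E2}
K^M_*(k)/2\,[b^{\pm\varpi/2}]
\end{equation}
consists of permanent cycles. By \ref{pre:W}(1), it is the associated graded ring of the $I$-adic filtration on $L_*(k)$. In characteristic $2$ it is all of $E_1$.

Suppose that the characteristic is not $2$. The Hopf element $\eta\in\pi_1GW(k)$ has image $-1$ in $K_1(k)$. It therefore defines a class in $\pi_1(\Fil^1)^{\tC}$ that is detected by $\tau$. This class vanishes in $\pi_1K(k)^{\tC}$, because $L_1(k)=0$. So it is the boundary of the only nonzero element $b$ of $\pi_2\Z^{\tC}$, and $d_1b=\tau$. By the Leibniz rule, $E_2$ is again the ring \eqref{eq:E2}.

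Finally, consider the finite spectral sequence for $T_q$. Its $E_2$-term agrees with \eqref{eq:E2} in weights less than $q-1$. In weight $q-1$ it is the cokernel of $d_1$, which contains the corresponding part of \eqref{eq:E2}. All classes of weight less than $q-1$ come from $L_*(k)$, so there are no further differentials. Hence $L_*(k)/I^qL_*(k)$ injects into $\pi_*T_q$. Moreover, $\pi_*T_{q+1}$ is generated by the image of $L_*(k)$ and by classes of weight $q$, and the latter vanish in $\pi_*T_q$.
\end{proof}

\begin{corollary}\label{cor:pro}
Let $J_r$ and $N_r$ be the image and the kernel of $\pi_*\cF_r(k)\to L_*(k)$. Then
\[
I^{r+1}L_*(k)\subset J_r,\qquad J_{2r}\subset I^rL_*(k),
\]
and $N_{2r+4}\to N_r$ is zero. In particular, for each $N$, the towers $\cF_r(k)/2$ are uniformly null as $k$ ranges over the fields with $I^N(k(\sqrt{-1}))=0$. The towers $\cF_r(k)$ are uniformly null as $k$ ranges over the fields with $I^N(k)=0$.
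\end{corollary}

\begin{proof}
By \ref{pre:mot}, the homotopy groups of $K(k)/\Fil^q$ above degree $2q$ are uniquely $2$-divisible, so they do not contribute to $T_q$. Also $\Fil^q$ is $q$-connective. This gives compatible maps
\begin{equation}\label{eq:inter}
(\tau_{\le2q}K(k))^{\tC}\longrightarrow T_q\longrightarrow(\tau_{\le q-1}K(k))^{\tC}.
\end{equation}
The first assertions now follow from Proposition \ref{prop:ss}. Thus $\pi_*\cF_r(k)$ and $I^rL_*(k)$ are isomorphic as pro-groups, with shifts of index independent of $k$.

If $I^N(k(\sqrt{-1}))=0$ and $r\geq N$, then $I^r$ has no $2$-torsion and $I^{r+1}/2\to I^r/2$ is zero, by \ref{pre:W}(3). The last two assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
By \eqref{eq:inter}, $K(k)^{\tC}=\lim_q T_q$. Proposition \ref{prop:ss} then gives (1). Since $W(k)\to\widehat W(k)$ is injective, the cofiber of \eqref{eq:map} has homotopy groups $\widehat W(k)/W(k)$ in degrees congruent to $n$ modulo $\varpi$, and no others.

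For (2), we must show that $\pi_iK^{\hC}$ surjects onto these groups. The boundary map $\pi_iK^{\tC}\to\pi_{i-1}K_{\hC}$ factors through $\pi_i(\tau_{\le r}K)^{\tC}$ for large $r$. So it vanishes on the closure of $I^q(k)$ for some $q$. That closure surjects onto $\widehat W(k)/W(k)$, as required.

The conditions in (3) are sufficient by Corollary \ref{cor:pro}. For necessity we use the following claim: if $F/k$ is a field extension and $\widehat W(k)\to\widehat W(F)$ has image in $W(F)$, then $I^r(k)$ maps to zero in $W(F)$ for some $r$.

Suppose not. Choose $r_m$-fold Pfister forms $\phi_m$ over $k$ that are nonzero in $W(F)$, with $r_{m+1}\ge r_m+2$. The sum $\sum_m\phi_m$ is represented over $F$ by a form $\phi$. Then $\phi-\phi_1-\dots-\phi_m$ lies in $I^{r_{m+1}}(F)$, and it has dimension less than $2^{r_{m+1}}$ for large $m$. By \ref{pre:W}(2) it vanishes for all large $m$. Hence $\phi_m=0$ in $W(F)$ for large $m$, a contradiction.

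If \eqref{eq:map} is an equivalence, apply the claim with $F=k$. If it is a $2$-adic equivalence, then $\widehat W(k)=W(k)+2\widehat W(k)$. Since $2=0$ in $W(k(\sqrt{-1}))$, the claim applies with $F=k(\sqrt{-1})$. By \ref{pre:W}(3), $I^{r+1}(F)=0$.
\end{proof}

\begin{lemma}\label{lem:local}
Fix integers $d$ and $e$. Let $R$ range over the local rings with $d(\Spec R)\le d$ that are either henselian with $\frac12\in R$, or regular of dimension at most $e$. Then the towers $\cF_r(R)/2$ are uniformly null. If no residue field of $\Spec R$ is allowed to be formally real, then the towers $\cF_r(R)$ are uniformly null.
\end{lemma}

\begin{proof}
In the henselian case, let $k$ be the residue field and $E$ the fiber of $KR(R)\to KR(k)$. By rigidity, $E^\varphi=0$ and $2$ is invertible on $E^e$. So $\cF_r(E)=0$. Lemma \ref{lem:tower} now shows that
\begin{equation}\label{eq:rigid}
\text{the towers }\fib\big(\cF_r(R)\to\cF_r(k)\big)\text{ are uniformly null.}
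\end{equation}
We conclude by Corollary \ref{cor:pro}.

In the regular case, filter $\KK R(R)$ by codimension of support. By descent, continuity and d\'evissage, the graded pieces are
\[
\bigoplus_{\operatorname{ht}\mathfrak p=p}KR^{[n-p]}(k(\mathfrak p)),\qquad 0\le p\le e.
\]
Each $\cF_r$ preserves these sums, and changing the shift of the duality only suspends $\cF_r$. So Corollary \ref{cor:pro} gives the assertion for the graded pieces. Lemma \ref{lem:tower}, applied $e$ times, gives it for $R$.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm:main} and \ref{thm:completion}]
Let $X$ be qcqs of Krull dimension $e$. Its Nisnevich topos has homotopy dimension at most $e$ \cite[Theorem 3.18]{CM}. Let $\KK_{\le r}$ be the Postnikov truncation of $\KK$ in Nisnevich sheaves, and put
\[
\cG_r(U)=\fib\big(\LL(U)\longrightarrow\KK_{\le r}(U)^{\tC}\big).
\]
Nisnevich descent is a condition on finite limits, so $\cG_r$ is a sheaf. The spectra $\KK_{\le r}(U)$ are $r$-truncated, so the Tate construction commutes with passage to stalks. Hence the stalk of $\cG_r$ at a point $u$ of an \'etale $X$-scheme $U$ is $\cF_r(\cO^h_{U,u})$, and $\cG_r$ is the sheafification of $\cF_r$. The fiber of $\KK(X)\to\KK_{\le r}(X)$ is $(r+1-e)$-connective. Therefore
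\begin{equation}\label{eq:lim}
\cF(X)\simeq\lim_r\cG_r(X).
\end{equation}

Suppose that $X$ is admissible. The residue fields of $\Spec\cO^h_{U,u}$ are separable algebraic extensions of residue fields of $X$, so Lemma \ref{lem:local} applies to all stalks. Thus for each $r$ there is an $r'$ such that $\cG_{r'}/2\to\cG_r/2$ is zero on homotopy sheaves. By the descent spectral sequence, a composite of $e+1$ such maps is zero on the homotopy groups of global sections. Now \eqref{eq:lim} gives $\cF(X)/2=0$. If no residue field is formally real, the same argument works integrally. This proves Theorem \ref{thm:main}.

Suppose instead that $2$ is invertible on $X$. The sheaf $\pi_q\cG_r$ maps to the Nisnevich sheaf associated with $L_q^{[n]}(-,\cL)$. By \eqref{eq:rigid} and Corollary \ref{cor:pro}, the kernels form a pro-zero tower. The images are cofinal with the $\mathbf I^r(\cL)$ if $q\equiv n\bmod4$, and are zero otherwise. Filter \eqref{eq:lim} by the spectra $\lim_rR\Gamma(X,\tau_{\ge q}\cG_r)$. The graded pieces are those of Theorem \ref{thm:completion}. The $q$th piece has homotopy only in degrees from $q-e-1$ to $q$, and the filtration is complete and exhaustive for the same reason. So the spectral sequence converges strongly.
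\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:QL}]
Let $\mathcal Y$ be the fiber of $\KK/2^\nu\to(\KK/2^\nu)^{\et}$. It is uniformly bounded above and has zero \'etale stalks. Hence $\mathcal Y^{\hC}$ has zero stalks, and it satisfies the same upper bound. Every qcqs \'etale $X$-scheme is admissible, so Theorem \ref{thm:main} gives a fiber sequence of presheaves
\[
\mathcal Y^{\hC}\longrightarrow\mathbb GW/2^\nu\longrightarrow\big((\KK/2^\nu)^{\et}\big)^{\hC}.
\]
The last term is an \'etale hypersheaf. It is therefore the hypersheafification of the middle term.
\end{proof}

We turn to singular rings. The obstruction is the following finiteness property.

\begin{lemma}\label{lem:compact}
Let $R$ be a countable commutative ring for which \eqref{eq:map} is a $2$-adic equivalence. Let $A$ be a finite commutative ring, and suppose given a Poincar\'e functor from perfect $A$-complexes with $A$-valued symmetric forms to perfect $R$-complexes with $R[\delta]$-valued symmetric forms. Then the induced map $L_0(A)\to L_0^{[\delta]}(R)/2$ has finite image.
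\end{lemma}

\begin{proof}
The $K$-groups and $L$-groups of $R$ are countable. By hypothesis, so is the group $H=\pi_0(K^{[\delta]}(R)^{\tC}/2)$, and it contains $L_0^{[\delta]}(R)/2$. Consider the Milnor sequence for the tower $(\tau_{\le r}K^{[\delta]}(R))^{\tC}/2$. Its $\lim^1$ term is a subgroup of $H$. But $\lim^1$ of a tower of countable groups is either zero or uncountable \cite{Gra}. So $H=\lim_r H_r$, where $H_r$ is $\pi_0$ of the $r$th stage.

The groups $K_i(A)$ are finite for $i>0$, and $K_0(A)$ is finitely generated. Hence $P=\pi_0K(A)^{\tC}$ is the limit of the finite groups $\pi_0(\tau_{\le r}K(A))^{\tC}$. The map $P\to H$ comes from a map of towers, so its kernel is closed. A closed subgroup of countable index in a compact group is open, by Baire's theorem. Thus $P$ has finite image in $H$, and the map $L_0(A)\to H$ factors through $P$.
\end{proof}

\begin{prelim}\label{setup}\textbf{A functor from a finite ring.}
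Let $(\Lambda,\delta)$ be either $(\FF_2,0)$ or $(\Z,1)$. Let $Q$ be a smooth $\Lambda$-algebra such that $\bar Q=Q/2Q$ has a $2$-basis consisting of units. Let $\fm\subset Q$ be a maximal ideal containing $2$, with residue field $\kappa$. Let $f_1,\dots,f_c\in\fm^2$ be a regular sequence with $c\ge1$, and put
\[
R=Q/(f_1,\dots,f_c).
\]

The ring $S=\bar Q^{1/2}$ is free over $\bar Q$ on the square roots of the square-free monomials in the $2$-basis. Let $S\to\bar Q$ take the coefficient of $1$. The associated bilinear form is diagonal with unit entries. Compose with the identity of $\bar Q$ if $\delta=0$, and with the Bockstein $\bar Q\to Q[1]$ if $\delta=1$. We get a map $\tr\colon S\to Q[\delta]$ that induces an equivalence $S\simeq\hom_Q(S,Q[\delta])$.

Let $F=\FF_2[s_1,\dots,s_c]$ map to $S$ by $s_i\mapsto\sqrt{f_i}$. Let $\Z[t]=\Z[t_1,\dots,t_c]$ map to $F$ and $Q$ by $t_i\mapsto s_i^2$ and $t_i\mapsto f_i$. Base change along $t_i\mapsto0$ turns $F$, $S$ and $Q$ into
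\[
A=F/(s_1^2,\dots,s_c^2),\qquad R'=S\otimes_FA=S\otimes_QR,\qquad R.
\]
Here $A=\FF_2[G]$, where $G=C_2^c$ is generated by the $1+s_i$. Extension of scalars to $R'$, followed by restriction to $R$ and by $\tr$, is a Poincar\'e functor $\Phi$ as in Lemma \ref{lem:compact}. We also write $\Phi=R'\otimes_A-=S\otimes_F-$ on all complexes.

Put $M=\Phi(\FF_2)$. This is the Koszul complex of the $\sqrt{f_i}$ over $S$. Squaring identifies its underlying complex with $R\otimes_\Lambda\FF_2$, so $M$ has homotopy only in degrees $0$ and $1$.

Put $B_A=A^{\tC}$ and $B=(R[\delta])^{\tC}$, as in \ref{pre:Wu}. By naturality, $w_{\Phi X}=\theta\circ\Phi(w_X)$, where
\[
\theta\colon\Phi(B_A)\longrightarrow(R')^{\tC}\overset{\tr}{\longrightarrow}B.
\]
The Tate-valued Frobenius of $A$ is induced on $G$ by squaring, so it factors through $\FF_2$. Hence for each $j$ there is an $A$-linear map $\lambda_j\colon\FF_2[j]\to B_A$ representing $1\in A=\pi_jB_A$.

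Let $J=\Z$ if $\delta=0$, and let $J$ be the set of odd integers if $\delta=1$.
\end{prelim}

\begin{lemma}\label{lem:split}
The maps $\theta\Phi(\lambda_j)$ induce an $R$-linear equivalence $\bigoplus_{j\in J}M[j]\simeq B$. Let $p_j\colon B\to M[j]$ be the projections. Then the restriction of $p_j\theta$ to $\Phi(\tau_{>j}B_A)$ is null as a map of $Q$-modules.
\end{lemma}

\begin{proof}
Both statements can be checked over $Q$. The map $\theta$ is the base change, along $\Z[t]\to\Z$, of
\[
\theta_0\colon S\otimes_FF^{\tC}\longrightarrow S^{\tC}\overset{\tr}{\longrightarrow}(Q[\delta])^{\tC}.
\]
Here $\Z[t]$ acts on the Tate constructions through its action on the coefficients, not through Frobenius. Put
\[
B^{\ge j}=\tau_{\ge j}\big((Q[\delta])^{\tC}\big)\otimes_{\Z[t]}\Z.
\]
This is an exhaustive filtration of $B$ by $Q$-modules, and $B^{\ge j}$ is $j$-connective. The $s_i^2$ form a regular sequence on $\pi_*F^{\tC}$, so $\tau_{\ge j}B_A=(\tau_{\ge j}F^{\tC})\otimes_{\Z[t]}\Z$. As $S\otimes_F-$ preserves connectivity, $\theta$ refines to a filtered map $\Phi(\tau_{\ge j}B_A)\to B^{\ge j}$.

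The group $\pi_j(Q[\delta])^{\tC}$ is $\bar Q$ for $j\in J$, and is zero otherwise. The group $\pi_jF^{\tC}$ is $F$, with $F$ acting through squaring, so it is free on the square-free monomials in the $s_i$. The monomial $1$ gives a summand $S$ of $S\otimes_F\pi_jF^{\tC}$, on which $t_i$ acts as $\sqrt{f_i}$. For $j\in J$, the map $\theta_0$ sends this summand to $\bar Q$ by $x\mapsto x^2$, which is a bijection.

After base change along $\Z[t]\to\Z$, this says that $\theta\Phi(\lambda_j)$ induces an equivalence $M[j]\simeq B^{\ge j}/B^{\ge j+1}$. Consequently $\bigoplus_{i\in J,\,i\ge j}M[i]\simeq B^{\ge j}$ for all $j$. Both assertions follow.
\end{proof}

Let $V=\hom_R(R',\kappa)$. It is a bounded complex of finite-dimensional $\kappa[G]$-modules, and
\[
H^*(G;V)=\Ext_R^*(M,\kappa).
\]
The inverse of the form on $R'$ comes from a map of $R'$-bimodules $R'[\delta]\to R'\otimes_RR'$. Since $G$ has exponent $2$, this inverse is invariant under the diagonal action of $G$. We obtain a perfect $G$-invariant pairing $V\otimes_\kappa V\to\kappa[-\delta]$, and thus a cup product pairing on $H^*(G;V)$ with values in
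\[
H=H^*(G;\kappa)=\kappa[\xi_1,\dots,\xi_c].
\]

\begin{lemma}\label{lem:pair}
There are homogeneous classes $v,v'\in H^*(G;V)$ with $v\cup v'\neq0$.
\end{lemma}

\begin{proof}
Let $H'$ be the graded field obtained from $H$ by inverting all nonzero homogeneous elements. The functor $H^*(G;-)\otimes_HH'$ is symmetric monoidal on bounded complexes of finite-dimensional $\kappa[G]$-modules. Indeed, its K\"unneth map is a transformation of cohomological functors that is bijective on $\kappa$, and $\kappa$ generates this category. So the pairing on $H^*(G;V)\otimes_HH'$ is perfect. It remains to show that the finitely generated $H$-module $H^*(G;V)$ is not torsion.

The ring $S$ is regular, and its residue field above $\fm$ is the finite field $\kappa$. So $\kappa\otimes_SM$ lies in the thick subcategory of $R$-complexes generated by $M$. Represent $R$ by the Koszul algebra over $Q$ on generators $e_i$ with $de_i=f_i$. Represent $M$ by the Koszul algebra over $S$ on generators $e_i'$ with $de_i'=\sqrt{f_i}$. Then $e_i$ acts on $M$ as $\sqrt{f_i}\,e_i'$. After tensoring with $\kappa$ over $S$, the differential and this action both vanish. Thus $\kappa\otimes_SM$ is a nonzero sum of shifts of $\kappa$, and $\kappa$ lies in the thick subcategory generated by $M$.

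Since $f_i\in\fm^2$, the Poincar\'e series of $\Ext_R^*(\kappa,\kappa)$ is $(1+z)^{\dim Q_\fm}/(1-z^2)^c$ \cite{Tat}. The series of $\Ext_R^*(M,\kappa)$ must therefore have a pole of order at least $c$ at $z=1$. This is impossible for a finitely generated torsion $H$-module.
\end{proof}

\begin{proposition}\label{prop:fail}
For $R$ as in \ref{setup}, the map $\Phi\colon L_0(A)\to L_0^{[\delta]}(R)/2$ has infinite image. Hence \eqref{eq:map} is not a $2$-adic equivalence for $R$, for any $n$.
\end{proposition}

\begin{proof}
For $j\in J$, put $\iota_j=(p_j\otimes p_j)\iota$, with $\iota$ as in \eqref{eq:iota}. Its target is killed by $2$, because $M$ is an $R$-algebra in which $2=0$. A map from a perfect complex to $\bigoplus_j M[j]$ has only finitely many nonzero components. So each element of $L_0^{[\delta]}(R)$ is killed by all but finitely many $\iota_j$. It therefore suffices to show that $\iota_j\Phi\neq0$ for infinitely many $j$.

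Take $v,v'$ as in Lemma \ref{lem:pair}. After multiplying $v$ by a monomial, we may assume that $v\cup v'$ contains a monomial $\xi_1^{n_1}\cdots\xi_c^{n_c}$ with all $n_i\ge2$ and $\sum n_i=-2j$. Here $j$ is odd, and $-j$ can be made as large as we like. Put
\[
N=\mathbb{RP}^{n_1}\times\dots\times\mathbb{RP}^{n_c},
\]
with its standard map to $BG$. Then $\langle v\cup v',[N]\rangle\ne0$.

The mod-$2$ cochains of the universal cover $\widetilde N$ form a symmetric Poincar\'e complex of dimension $-2j$ over $A$ \cite{Ran}. There is an equivalence $\FF_2\otimes S^\sigma\simeq\FF_2[1]$ of spectra with $C_2$-action. So the shift
\[
X=C^*(\widetilde N;\FF_2)[-j]\simeq C_*(\widetilde N;\FF_2)[j]
\]
has a nondegenerate $A$-valued form, and defines a class in $L_0(A)$. Let $\alpha\colon X\to\FF_2[j]$ be the augmentation. Its fiber is $(j+2)$-connective.

The form on $\Phi X=C_*(N;R')[j]$ is Poincar\'e duality with coefficients in $R'$. The dual pairing on $\hom_R(\Phi X,\kappa)=C^*(N;V)[-j]$ is thus the cup product followed by evaluation on $[N]$. The map $\Phi\alpha$ induces restriction from $BG$ to $N$. Hence, if we regard $v$ and $v'$ as maps from $M$ to shifts of $\kappa$, their product takes the value $\langle v\cup v',[N]\rangle$ on $(\Phi\alpha\otimes\Phi\alpha)(c_{\Phi X})$. In particular,
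\begin{equation}\label{eq:nonzero}
(\Phi\alpha\otimes\Phi\alpha)(c_{\Phi X})\neq0.
\end{equation}

Next we identify the Wu class. On $\pi_j$, the map $w_X$ sends the generator to an element $a\in A=\pi_jB_A$. After base change to $\FF_2$, this element is computed by $Sq^0$ on the top cohomology of $N$. So $a$ has augmentation $1$ and is a unit. Multiply the form by $a^{-1}$. This does not affect \eqref{eq:nonzero}, since $a$ acts trivially on $\FF_2$. Now $w_X-\lambda_j\alpha$ lifts to $\tau_{>j}B_A$. By Lemma \ref{lem:split}, the maps $p_jw_{\Phi X}$ and $\Phi\alpha$ agree over $Q$.

The fiber of $\Phi\alpha$ is $(j+2)$-connective, and $M[j]$ is $(j+1)$-truncated. So composition with $\Phi\alpha$ is a bijection
\[
[M[j],M[j]]\longrightarrow[\Phi X,M[j]],
\]
both over $R$ and over $Q$. It follows that $p_jw_{\Phi X}=h\circ\Phi\alpha$ for an $R$-linear endomorphism $h$ of $M[j]$ that is the identity over $Q$. Thus $h$ is an equivalence. By \eqref{eq:nonzero},
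\[
\iota_j(\Phi X)=(h\otimes h)(\Phi\alpha\otimes\Phi\alpha)(c_{\Phi X})\ne0.
\]
This proves the first assertion. The second follows from Lemma \ref{lem:compact}, since changing $n$ only shifts the fiber of \eqref{eq:map}.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm:singular} and Corollary \ref{cor:iff}]
Take $\Lambda=\FF_2$ if $2=0$ in $\cO_{X,x}$, and $\Lambda=\Z$ otherwise. Embed a neighborhood of $x$ in an affine space over $\Lambda$. Cut this space by a maximal set of equations of $X$ whose linear parts at $x$ are independent. We get a scheme $\Spec Q$ that is regular at $x$, in which the ideal of $X$ lies in $\fm^2$. It is smooth over $\Lambda$ near $x$; for $\Lambda=\Z$ this uses $2\notin\fm_x^2$.

After shrinking, the ideal of $X$ is generated by a regular sequence, which is nonempty because $x$ is singular. Choose \'etale coordinates on $\Spec\bar Q$ near $x$, and add $1$ to those that vanish at $x$. After shrinking again, they form a $2$-basis of units. Proposition \ref{prop:fail} now applies to all sufficiently small principal neighborhoods. This proves the theorem.

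Every point of characteristic $2$ specializes to a closed point of characteristic $2$. So the corollary follows from Theorems \ref{thm:main} and \ref{thm:singular}.
\end{proof}

\section{Applications}\label{sec:appl}

Let $GW_{\mathrm{cl}}(R)$ be the group completion of the groupoid of nondegenerate symmetric bilinear forms on finitely generated projective $R$-modules. Our first application concerns the homotopy limit problem for this classical theory.

\begin{theorem}\label{thm:classical}
Consider the maps
\begin{equation}\label{eq:cl}
\pi_i\big(GW_{\mathrm{cl}}(R)/2^\nu\big)\longrightarrow\pi_i\big(K(R)^{\hC}/2^\nu\big).
\end{equation}
\begin{enumerate}
\item If $R$ is regular noetherian of finite dimension and $d(\Spec R)<\infty$, then \eqref{eq:cl} is bijective for all $i>\dim R$.
\item If \eqref{eq:map} is not a $2$-adic equivalence for $R$, then for $\nu=1$ the map \eqref{eq:cl} fails to be bijective for infinitely many $i>0$.
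\end{enumerate}
\end{theorem}

\begin{proof}
By \cite{HS}, $GW_{\mathrm{cl}}(R)$ is the connective cover of the genuine symmetric theory $GW^{gs}(R)$. In case (1), the map $L^{gs}_i(R)\to L_i(R)$ is bijective for $i\ge\dim R-1$ and injective for $i=\dim R-2$ \cite[Theorem 6]{CDH3}. The map $GW^{gs}\to GW$ has the same fiber, so (1) follows from Theorem \ref{thm:main}.

For (2) we argue as in \cite[\S3.1]{CDH3}. Suppose that \eqref{eq:cl} is bijective for large $i$. Then $L^{gs}(R)/2\to K(R)^{\tC}/2$ is an isomorphism on homotopy groups in large degrees. The map $L(R)\to K(R)^{\tC}$ is the colimit over $m$ of the $(-4m)$-fold shifts of $L^{gs}(R)\to K(R)^{\tC}$ along the periodicity maps. It is therefore an equivalence mod $2$.
\end{proof}

\begin{corollary}
Both \eqref{eq:map} and its classical version fail to be $2$-adic equivalences, even in large degrees, for the rings
\[
\Z/2^a\quad(a\ge2),\qquad \FF_2[x]/x^a\quad(a\geq2),\qquad\Z[\Gamma],
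\]
where $\Gamma$ is any finite abelian group of even order.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:fail} with $(Q,f_1)$ equal to $(\Z,2^a)$, to $(\FF_2[u^{\pm1}],(u+1)^a)$, or to $(\Z[u^{\pm1}],u^{2^b}-1)$ with $b\geq1$. The last case gives the group ring of a cyclic $2$-group, and one such ring is a retract of $\Z[\Gamma]$. The fiber of \eqref{eq:map} is $4$-periodic, so the failure occurs in arbitrarily large degrees. The classical case follows from Theorem \ref{thm:classical}(2).
\end{proof}

For rings of integers in number fields, inverting $2$ does not change the $2$-local Grothendieck-Witt groups in positive degrees \cite{CDH3}. Our second application is an analog in higher dimensions.

\begin{theorem}
Let $X$ be a regular scheme of finite type over $\Z$ whose fiber $X_{\FF_2}$ has dimension at most $e$. Then for all $n$, $\cL$ and $\nu\geq1$, the map
\[
GW_i^{[n]}(X,\cL;\Z/2^\nu)\longrightarrow GW_i^{[n]}(X[\tfrac12],\cL;\Z/2^\nu)
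\]
is bijective for $i>e+1$ and injective for $i=e+1$. If $X$ is an $\FF_2$-scheme, then $GW_i^{[n]}(X,\cL;\Z/2^\nu)=0$ for $i>e$.
\end{theorem}

\begin{proof}
The fiber of $K(X)\to K(X[\frac12])$ is the $K$-theory of coherent sheaves on $X_{\FF_2}$. It has a finite filtration by sums of $K$-theory spectra of fields of transcendence degree at most $e$ over $\FF_2$. By \cite{GL}, its mod-$2^\nu$ homotopy vanishes above degree $e$. Homotopy fixed points preserve this bound. Now apply Theorem \ref{thm:main} to $X$ and to $X[\frac12]$.
\end{proof}

\end{document}
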